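\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\sect}[1]{\bigskip\noindent\textbf{#1}\par\medskip}
\newcommand{\pf}{\smallskip\noindent\textit{Proof.}\ }
\newcommand{\qed}{\hfill$\square$}

\begin{document}

\begin{center}
{\Large Diophantine sets over the integers of a $\Z_p$-extension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small \textbf{Abstract.} Let $L$ be any $\Z_p$-extension of any number field. We determine all diophantine sets over $\OO_L$: they are the sets that are stable under an open subgroup of the Galois group and listable relative to $L$. Hilbert's Tenth Problem for $\OO_L$ is therefore exactly as hard as the halting problem with oracle $L$. We also treat subrings of $L$ in which a set of primes of density close to one is inverted.}
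\end{quote}

\sect{Introduction.}

A subset of $R^r$ is \emph{diophantine} over a ring $R$ if it is a projection of the set of solutions of finitely many polynomial equations over $R$. By the theorem of Davis, Putnam, Robinson and Matiyasevich (DPRM, see \cite{Davis}), the diophantine sets over $\Z$ are the listable ones, and so Hilbert's Tenth Problem for $\Z$ is undecidable. Cornelissen, Pheidas and Zahidi \cite{CPZ} showed that $\Z$ is diophantine over the ring of integers $\OO_K$ of a number field if $K$ carries an elliptic curve of rank one and a division-ample set. The hypotheses were removed by Koymans and Pagano \cite{KP} and by Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS}; see also \cite{Zywina}.

In infinite degree, the closest result is that of Mazur, Rubin and Shlapentokh \cite{MRS1}. It defines $\OO_K$ in $\OO_L$ if some abelian variety has the same positive rank over $K$ and $L$, and if moreover $L$ is totally real or quadratic over a totally real field. In particular, $\Z$ is diophantine over the integers of a finitely ramified abelian extension of $\Q$ (see the appendix to \cite{MRS2}). The papers \cite{RW} and \cite{MuR} concern the finite layers of $\Z_p$-extensions.

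In infinite degree a definition of $\Z$ no longer gives the DPRM theorem, since there is no finite basis in which to write an element. We prove the full DPRM theorem for all $\Z_p$-extensions, with no arithmetical hypothesis. Fix a computable presentation of $\overline{\Q}$. A set is \emph{listable relative to} $L\subset\overline{\Q}$ if it is enumerated by a Turing machine that may ask which algebraic numbers lie in $L$.

\head{Theorem 1.} {\sl Let $K$ be a number field, $p$ a prime and $L/K$ a $\Z_p$-extension. A set $X\subseteq\OO_L^r$ is diophantine over $\OO_L$ if and only if

(i) $X$ is stable under an open subgroup of $\Gal(L/K)$, and

(ii) $X$ is listable relative to $L$.

\noindent Consequently Hilbert's Tenth Problem for $\OO_L$ is Turing equivalent to the halting problem with oracle $L$. In particular it is undecidable, even with that oracle.}

\medskip

For the cyclotomic $\Z_p$-extension, (ii) just says that $X$ is listable. For every $L$, the theorem applies to $\Z$, to the non-units, to the roots of unity, to the totally real integers, and to the graphs of $x\mapsto[\Q(x):\Q]$ and $(x,n)\mapsto x^n$.

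Write $K_n$ for the layer of $L$ of degree $p^n$ over $K$. Part of the argument survives the inversion of most primes.

\head{Theorem 2.} {\sl Let $m\ge1$ and let $S$ be any set of finite primes of $K$, none of which splits completely in $K_m$. Let $R$ be the ring of elements of $L$ that are integral outside $S$. Then $R\cap K_n$ is diophantine over $R$ for some $n$.}

\medskip

Here $S$ can have density $1-p^{-m}$. Theorem A of the preprint \cite{NF}, which rests on OpenAI's proof of the $abc$ conjecture, states that $\Z$ is diophantine over every number field. Together with Theorem 2 it shows that $\Z$ is diophantine over each such $R$, so that Hilbert's Tenth Problem for $R$ is undecidable. Our proofs do not use \cite{NF}.

The elliptic curve of \cite{CPZ} is replaced by the following abelian variety.

\head{Proposition.} {\sl For every $\Z_p$-extension $L/K$ there is an abelian variety $A$ over $K$ such that $A(K)$ is infinite and $A(L)\otimes\Q$ is finite-dimensional.}

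\medskip

Its proof combines descent with prime values of linear forms, as in \cite{KP} and \cite{ABHS}. It also uses the twisting method of Mazur and Rubin \cite{MR} and Mazur's control argument \cite{Mazur}.

The archimedean estimate of Denef and Lipshitz used in \cite{CPZ} depends on the degree. We replace it by a version of Skolem's method that is uniform in the layer. It uses all primes above an auxiliary prime at once, as in \cite{Tri}, and passes to a subgroup of bounded order, as in \cite{Wash}. From it we obtain a diophantine way of confining any element of $\OO_L$ to a computable finite set, and this is what gives Theorem 1. Lemma 2.1 adapts an argument of Poonen \cite{Poonen}. A classification of a similar kind, for polynomial rings over infinite algebraic extensions of $\F_p$, is due to Demeyer \cite{Demeyer}.

\sect{1. Lemmas on $\Z_p$-extensions}

Let $G=\Gal(L/K)$ and let $R$ be as in Theorem 2; for empty $S$ it is $\OO_L$. Recall that $L/K$ is unramified outside $p$ and is ramified at some prime above $p$.

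\head{1.1 Lemma.} {\sl (i) $R-\{0\}$ is diophantine over $R$. Hence diophantine definitions over $R$ may use variables ranging over $L$, written as fractions.

(ii) For $z\in L^*$ and $z'\in L$, write $z\preceq z'$ if $v(z')\ge v(z)$ at every prime $v$ of $R$ with $v(z)>0$. This relation is diophantine over $R$.

(iii) Let $R'$ be the integral closure of $R$ in a finite extension $L'$ of $L$. If $X$ is diophantine over $R'$, then $X\cap R^r$ is diophantine over $R$.}

\pf These arguments are standard. (i) Take distinct rational primes $q,q'$ that split completely in $K_m$. They are not units in $R$. By the Chinese remainder theorem, $x\ne0$ if and only if $x$ divides $(qy-1)(q'y-1)$ for some $y\in R$.

(ii) The relation says that the numerator ideal of $z$ is coprime to the denominator ideal of $z'/z$. Equivalently, $yz'\in zR$ and $1-y\in zR$ for some $y\in R$.

(iii) Write each unknown in a basis of $L'/L$, and require its characteristic polynomial to have coefficients in $R$. \qed

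\medskip

The next statement is an immediate consequence of the asymptotic formula in \cite[Theorem 1.1]{Kai}.

\head{1.2 Lemma} (Kai). {\sl Let $F$ be a number field, and let $\psi_1,\dots,\psi_s\in\OO_F[X,Y]$ have degree one and pairwise linearly independent linear parts. Suppose that no prime of $F$ divides all values of $\prod\psi_j$. Then the points of $\OO_F^2$ at which each $\psi_j$ generates a power of a prime ideal do not lie on finitely many lines.}

\head{1.3 Definition.} For the rest of this section $K$ is totally complex, of degree $D$. Fix a prime $\ell\equiv1\bmod p^2$ that splits completely in $K$, and let $P=p^e$ be the exact power of $p$ dividing $\ell-1$. A \emph{test set} is a set $\mathcal{A}\subset\OO_K$ of representatives for $(\OO_K/\ell)^*$.

\head{1.4 Lemma.} {\sl Let $n\ge e$, and let $x\in K_n-K_{n-1}$ have positive valuation at all primes above $\ell$. Then every test set contains elements $a,a'$ such that the fractional ideal of $K_n$ generated by $(x-a)/(x-a')$ is not fixed by $\Gal(K_n/K_{n-1})$.}

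\pf Let $\gamma$ generate $\Gal(K_n/K)$ and put $h=\gamma^{p^{n-e}}$, which has order $P$. Take a primitive $P$-th root of unity $\xi\in\Z_\ell$ and form the idempotent
$$\varepsilon=\frac1P\sum_{i=0}^{P-1}\xi^{-i}h^i .$$
Since $\Q_\ell(\mu_{p^n})$ has degree $p^{n-e}$ over $\Q_\ell$, the ring $\mathfrak{o}=\varepsilon\Z_\ell[\Gal(K_n/K)]$ is isomorphic to $\Z_\ell[\mu_{p^n}]$. It is a discrete valuation ring.

For each of the $D$ homomorphisms $\tau:\OO_K\to\Z_\ell$, put $V_\tau=\OO_{K_n}\otimes_{\OO_K,\tau}\Z_\ell$. The $\ell$-adic logarithm maps the elements of $K_n$ prime to $\ell$ equivariantly to $\bigoplus_\tau V_\tau\otimes\Q$. By Dirichlet's theorem, $\OO_{K_n}^*\otimes\Q$ embeds in $D/2$ copies of the regular representation of $\Gal(K_n/K)$. So the $\mathfrak{o}$-module $U$ generated by $\varepsilon\log\OO_{K_n}^*$ has rank at most $D/2$.

Suppose that the conclusion fails for the test set $\mathcal{A}$. Fix $a_0\in\mathcal{A}$, and put $y_a=(x-a)/(x-a_0)$ and $\sigma=h^{P/p}$. Then $\sigma(y_a)/y_a$ is a unit. Since $\sigma-1$ acts on the image of $\varepsilon$ as the $\ell$-adic unit $\xi^{P/p}-1$, we get $\varepsilon\log y_a\in U$. We will produce $D$ independent elements of $U$.

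Fix $\tau$ and let $b_{\tau,k}$ be the component of $\varepsilon(x^k)$ in $V_\tau$. We have $b_{\tau,0}=0$. The $h^ix$ are distinct elements of $K_n$, so their Vandermonde determinant is invertible in $V_\tau\otimes\Q$. Hence $b_{\tau,1},\dots,b_{\tau,P-1}$ are not all zero. Let $\nu_\tau$ be maximal such that they all lie in $\ell^{\nu_\tau}V_\tau$, and choose $1\le k_\tau<P$ with $b_{\tau,k_\tau}\notin\ell^{\nu_\tau+1}V_\tau$.

The polynomial $\prod_i(Y-h^ix)$ gives a recurrence $b_{\tau,k}=\sum_{j=1}^Pc_jb_{\tau,k-j}$ with $c_j\in\ell^jV_\tau$. By induction, $b_{\tau,k}\in\ell^{\nu_\tau+k-P+1}V_\tau$ for $k\ge P$. For such $k$ we also have $v_\ell(k)\le k-P$, because $P<\ell$. As $\varepsilon\log(-a)=0$, expanding the logarithm gives
\begin{equation}\label{exp}
\bigl(\varepsilon\log(x-a)\bigr)_\tau\equiv-\sum_{k=1}^{P-1}\tau(a)^{-k}\,\frac{b_{\tau,k}}{k}\pmod{\ell^{\nu_\tau+1}V_\tau}.
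\end{equation}

Put $w_\tau=\sum_{a\in\mathcal{A}}\tau(a)^{k_\tau}\,\varepsilon\log y_a\in U$. For $1\le k<P$ and varying $\tau$, the characters $a\mapsto\tau(a)^k$ of $(\OO_K/\ell)^*=(\F_\ell^*)^D$ are distinct and non-trivial. By (\ref{exp}) and orthogonality,
$$(w_\tau)_\tau\notin\ell^{\nu_\tau+1}V_\tau,\qquad (w_{\tau'})_\tau\in\ell^{\nu_\tau+1}V_\tau\quad(\tau'\ne\tau).$$
In a non-trivial relation $\sum\theta_\tau w_\tau=0$ over $\mathfrak{o}$ we may assume that some $\theta_\tau$ is a unit, and its $\tau$-component then contradicts the last display. So $U$ has rank at least $D$, which is impossible. \qed

\head{1.5 Definition.} Fix a $\Z$-basis $\alpha_1,\dots,\alpha_D$ of $\OO_K$, and test sets $\mathcal{A}_1,\dots,\mathcal{A}_D$ with $\mathcal{A}_i\subset\alpha_i+p\OO_K$.

A \emph{certificate} is a tuple $\mathbf{M}=(M_1,\dots,M_D;N)$, with $M_i\in\OO_K-\{0\}$ and $N\ge e$ an integer, that has the following property. For each cyclic extension $F/K$ of degree $p^N$ unramified outside $p$, there is an $i$ such that no prime factor of $M_i$ splits completely in $F$.

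An element $x\in L$ \emph{obeys} $\mathbf{M}$ if $x=u/v$, where $u\in\ell\OO_L$, $v\in1+\ell\OO_L$, and
$$\prod_{a\in\mathcal{A}_i}(u-av)\ \Big|\ M_i\qquad(1\le i\le D).$$

For given $N$ the fields $F$ form a computable finite list. So one can decide whether a tuple is a certificate, and no knowledge of $L$ is needed for this.

\head{1.6 Lemma.} {\sl From a certificate $\mathbf{M}$ one can compute, without an oracle, a finite set $C(\mathbf{M})\subset\overline{\Q}$ that contains every $x\in L$ obeying $\mathbf{M}$.}

\pf Let $i$ be an index given by the definition for $F=K_N$. Let $x$ obey $\mathbf{M}$ and write $K(x)=K_n$. The quotients $(x-a)/(x-a')$ with $a,a'\in\mathcal{A}_i$ are units outside $M_i$. If $n\ge N$, each prime of $K_n$ dividing $M_i$ has a non-trivial decomposition group over $K$, and so is fixed by $\Gal(K_n/K_{n-1})$. This contradicts Lemma 1.4. Hence $x\in K_N$.

For distinct $a,a',a''\in\mathcal{A}_i$ we have
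$$(a'-a'')\,\frac{x-a}{x-a''}-(a-a'')\,\frac{x-a'}{x-a''}=a'-a .$$
This is a linear equation with non-zero coefficients in two elements of $K_N$ that are units outside $M_i$. Such an equation has finitely many solutions, and Baker's method computes them \cite[Chapter 4]{EG}. Each solution determines at most one $x$. Let $C(\mathbf{M})$ consist of the values obtained in this way for all $i$ and all fields $F$ on the list. \qed

\head{1.7 Lemma.} {\sl For each $y\in\OO_L$ there are an integer $k\ne0$, a certificate $\mathbf{M}$, and elements $x,x'$ obeying $\mathbf{M}$ such that $ky=x-x'$.}

\pf Let $y\in K_n$ and put $k=\ell p^{n+3}$. Choose integers $u_0,v_0$ with $(u_0,v_0)\equiv(0,1)\bmod\ell$ and $(u_0,v_0)\equiv(1,p^2)\bmod p^{n+3}$. Put $u=u_0+kX$ and $v=v_0+kY$, and consider the polynomials $u-bv$, where $b$ runs through the union of the sets $\mathcal{A}_i$ and $\mathcal{A}_i+ky$. Their values are prime to $\ell p$. Modulo any other prime we can arrange $(u,v)\equiv(1,0)$. By Lemma 1.2 we may therefore choose $X,Y\in\OO_{K_n}$ such that each $u-bv$ generates a prime power.

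Put $x=u/v$ and $x'=(u-kyv)/v$. Let $W_i$ be the set of values $u-bv$ with $b\in\mathcal{A}_i\cup(\mathcal{A}_i+ky)$, and let $M_i$ be the product of their norms to $K$. It remains to find an $N$ that completes the $M_i$ to a certificate.

For $w\in W_i$, the norm $\mathrm{N}w\in\OO_K$ has a single prime factor. Moreover, for some $a\in\mathcal{A}_i$,
$$\mathrm{N}w\equiv(1-p^2a)^{p^n}\equiv1-p^{n+2}\alpha_i\pmod{p^{n+3}}.$$
Consider an arbitrary $\Z_p$-extension of $K$, given by an id\`ele class character $\chi$ with values in $\Z_p$. On $1+p^2(\OO_K\otimes\Z_p)$ we have $\chi=\lambda\circ\log$ for a non-zero linear form $\lambda$ on $K\otimes\Q_p$. Choose $i$ with $|\lambda(\alpha_i)|_p$ maximal. Then $\lambda(\log\mathrm{N}w)\ne0$ for all $w\in W_i$. By reciprocity, no prime factor of $M_i$ splits completely in this $\Z_p$-extension.

Call a cyclic $p$-extension of $K$ unramified outside $p$ \emph{bad} if every $M_i$ has a prime factor that splits completely in it. Subextensions of bad extensions are bad, and there are finitely many of each degree. If there were bad extensions of every degree, K\"onig's lemma would give a $\Z_p$-extension contradicting the previous paragraph. So every large $N$ will do. \qed

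\sect{2. Lemmas on abelian varieties}

\noindent\textbf{2.1 Lemma.} {\sl Let $A$ be an abelian variety over $K$ with $A(K)\otimes\Q=A(L)\otimes\Q\ne0$. There is a set $\Sigma\subseteq K$, diophantine over $R$, whose closure in $\prod_{v\in V}K_v$ contains $\Z$ for every finite set $V$ of finite primes.}

\pf Embed $A$ in projective space so that $0$ is the origin of an affine chart with coordinates $X_1,\dots,X_s$. Take a large prime $q\ne p$ that splits completely in $K_m$. Let $\Gamma$ be the set of points of $A(L)$ in this chart whose coordinates all have the form $qa/(1+qb)$ with $a,b\in R$. This is the kernel of reduction at the primes above $q$. It is torsion-free, because $q$ is odd and unramified in $L$.

For $Q\in\Gamma$ and $\sigma\in G$, the point $\sigma Q-Q\in\Gamma$ is torsion by hypothesis, hence zero. So $\Gamma$ is a subgroup of finite index in $A(K)$, and the coordinates of its points form an infinite diophantine subset $\Theta$ of $K$. Put $\varphi_c=\sum_ic^iX_i$ and
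$$\Sigma=\{\varphi_c(Q')/\varphi_c(Q)\ :\ c\in\Theta,\ Q,Q'\in\Gamma,\ \varphi_c(Q)\ne0\}.$$

Take $Q\in\Gamma-\{0\}$. For $v\in V$ the tangent vector $\log_vQ$ is non-zero, so $d\varphi_c(\log_vQ)$ is a non-zero polynomial in $c$. Choose $c\in\Theta$ that is not a root of any of these polynomials. For $k\in\Z$, the quotient $\varphi_c(k\,j!\,Q)/\varphi_c(j!\,Q)$ then tends to $k$ in each $K_v$ as $j\to\infty$. \qed

\head{2.2 A family of curves.} Let $N>6$ be a multiple of $p$, and let $t$ be a root of
$$p^N(t-1)^2+t=0 .$$
The other root is $1/t$, and both $t$ and $1-t$ are units outside $p$. The field $\Q(t)$ is imaginary quadratic. In it $p=\p_1\p_2$, with $|t|=|p|^N$ at $\p_1$ and $|t|=|p|^{-N}$ at $\p_2$.

For the rest of this section assume that $K$ contains $t$ and $\mu_{4p}$. The equation for $t$, and the same equation for $1/t$, show that $t$ is a $p$-th power in $K_v$ for all $v\mid p$.

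For $d\in K^*$ let $B=B_d$ be the Jacobian of the smooth projective curve
$$C_d:\quad y^p=\frac{dX}{(1-X)(X-t)} .$$
This cover of the line is totally ramified over $0,1,t,\infty$ and has genus $p-1$. The ring $\Z[\zeta_p]$ acts on $B$. For $\pi=1-\zeta_p$, the group $B[\pi]$ has order $p^2$. It contains the rational divisor classes
$$e_1=[0]-[t],\qquad e_2=[0]-[1],$$
which are supported on ramification points. If $ae_1+be_2=0$, then by Kummer theory $(X/(X-t))^a(X/(X-1))^b$ is a power of $X/((1-X)(X-t))$ modulo $p$-th powers in $\overline{\Q}(X)$. The order at $\infty$ shows that the exponent is divisible by $p$, and hence so are $a$ and $b$. Thus $B[\pi]=\F_pe_1\oplus\F_pe_2$, with trivial Galois action.

For a field $F\supseteq K$, let $\delta:B(F)/\pi\to H^1(F,B[\pi])$ be the Kummer map.

\head{2.3 Lemma.} {\sl Let $v\mid\p_i$ and suppose that $d$ is a $p$-th power in $K_v$. Then over $K_v$ there is a uniformization $B=T/\Lambda$, with $T$ a split torus and $\Lambda$ a constant lattice. For every finite extension $F/K_v$, the image of $\delta$ lies in $H^1(F,\F_p)e_i$.}

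\pf We may take $d=1$. The substitution $X\mapsto tX$ replaces $t$ by $1/t$ and interchanges $e_1$ and $e_2$, so we may also take $i=1$.

Cover the analytic curve by the preimages $V_1$ of $\{|X|\le|p|^3\}$ and $V_2$ of $\{|X|\ge|p|^{N-3}\}$. Both are geometrically connected, since each contains a totally ramified point. The binomial series gives $p$-th roots of $1-X$ on $V_1$ and of $g=X/(X-t)$ on $V_2$. Hence $V_1\cap V_2$ is a disjoint union of $p$ annuli, each defined over $K_v$.

By Mayer--Vietoris, the group $H^1(C_1^{\rm an},\Z)$ of the geometric curve contains a subgroup of rank $p-1$ on which Galois acts trivially. The rank of the whole group is the potential toric rank of $B$, which is at most $p-1$. So $C_1$ is geometrically a Mumford curve, and Galois acts trivially on the whole group. This gives the uniformization, with $T=H^1(C_1^{\rm an},\Z)\otimes\mathbf{G}_m$. The map $T\to B$ sends a locally constant cocycle to the line bundle it defines (see \cite{BL}, \cite[Chapter 6]{FvdP}).

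Since $g=y^p(1-X)$, the function $g$ has a meromorphic $p$-th root on each of $V_1$ and $V_2$. These roots are local equations for $[0]-[t]$, and their quotient is locally constant with values in $\mu_p$. So $e_1\in T[p]$. The group $T[\pi]$ has order $p$, and therefore $T[\pi]=\F_pe_1$. Finally $B(F)=T(F)/\Lambda$, so the image of $\delta$ comes from $H^1(F,T[\pi])$. \qed

\head{2.4 Lemma.} {\sl Let $v\nmid p$ and let $F/K_v$ be finite and unramified. If $v(d)=0$, the image of $\delta$ consists of unramified classes. If $p\nmid v(d)$, it contains no non-zero unramified class.}

\pf The four branch points are distinct modulo $v$, so $B$ has good reduction when $v(d)=0$. This proves the first statement.

If $p\nmid v(d)$, inertia acts on $B[p^\infty]$ through a surjection onto $\mu_p\subset\mathrm{Aut}(B)$. Hence $B(F^{\rm ur})[p^\infty]=B[\pi]$. As $B(F)$ has a uniquely $p$-divisible subgroup of finite index, every element of $B(F)/\pi$ is represented by some $b\in B[\pi]$. If $\delta(b)$ is unramified, then $b\in\pi\bigl(B(F^{\rm ur})[p^\infty]\bigr)=0$. \qed

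\head{2.5 Lemma.} {\sl Let $s$ be the (finite) number of primes of $L$ above $p$ whose decomposition group in $G$ is non-trivial. Suppose that $d$ is a $p$-th power at all primes above $p$, and that for some $n$
$$p^n>(p-1)\bigl(s+\dim\Sel_\pi(B/K_n)\bigr).$$
Then $B(L)\otimes\Q$ is finite-dimensional.}

\pf Write $\Sel$ for the $p^\infty$-Selmer group of $B$. The group $\Sel_\pi(B/K_n)$ maps onto $\Sel(K_n)[\pi]$. So $\Sel(K_n)$ has $\Z_p$-corank at most $(p-1)\dim\Sel_\pi(B/K_n)$.

Put $G'=\Gal(L/K_n)$. It has cohomological dimension one, so each class in $\Sel(L)^{G'}$ comes from $H^1(K_n,B[p^\infty])$. The obstruction to such a lift lying in $\Sel(K_n)$ belongs to the product of the groups $H^1(G'_v,B(L_w))$. Here $v$ runs through the primes of $K_n$, and $L_w$ is the union of the completions of the layers at a prime $w\mid v$.

For $v\nmid p$ this group is finite, and it vanishes at primes of good reduction \cite[I.3.8]{Milne}. For $v\mid p$, Lemma 2.3 and Hilbert's Theorem 90 embed it in $H^2(G'_v,\Lambda)$, which is $(\Q_p/\Z_p)^{p-1}$ if $G'_v\ne1$ and zero otherwise. Hence $\Sel(L)^{G'}$ has corank less than $p^n$.

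The dual of $\Sel(L)$ is a finitely generated $\Z_p[[G]]$-module, and by this bound it has rank zero. So the divisible part of $\Sel(L)$ has finite corank. For every $j$, the kernel of $B(K_j)\otimes\Q_p/\Z_p\to\Sel(L)$ lies in $H^1(L/K_j,B(L)[p^\infty])$, which has corank at most $2(p-1)$. The ranks of the groups $B(K_j)$ are therefore bounded. \qed

\sect{3. Proof of the theorems}

We assume the Proposition, which is proved in Section 4.

\head{3.1 Proof of Theorem 2.} By Lemma 1.1(iii) we may adjoin $\sqrt{-1}$ to $K$ and $L$. Let $A$ be given by the Proposition. The number of primes of $L$ above a prime of $S$ is bounded. After replacing $K$ by a layer we may thus assume that this number is always one, and that $A(K)\otimes\Q=A(L)\otimes\Q$.

In Definition 1.3, choose $\ell$ to split completely in $K_1$, so that no prime of $S$ divides $\ell$. Let $\mathcal{A}$ be a test set and let $\Sigma$ be as in Lemma 2.1. Consider the diophantine set $\mathcal{X}$ of all $x\in\ell R$ for which there are $s,s'\in\Sigma$ with $s'\ne0$ and
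$$\prod_{a\in\mathcal{A}}(x-a)\ \preceq\ s',\qquad s'\preceq x-s .$$
Every $x\in\ell\Z$ lies in $\mathcal{X}$. To see this, first let $s'$ approximate a non-zero integer divisible by $\prod(x-a)$, and then let $s$ approximate $x$.

Conversely let $x\in\mathcal{X}$, $\sigma\in G$ and $a\in\mathcal{A}$. Since $\sigma$ fixes $s$ and $s'$, we also have $s'\preceq\sigma x-s$. At a prime $v$ of $R$ with $v(x-a)>0$ it follows that
$$v(\sigma x-x)\ge v(s')\ge v(x-a).$$
So $x-a$ divides $\sigma(x-a)$ in $R$. The same holds for $\sigma^{-1}$, so the quotient is a unit of $R$. It is also a unit at the primes above $S$, because $G$ fixes these. Thus $G$ fixes the ideal of each $x-a$, and Lemma 1.4 gives $x\in K_e$.

We have shown that $\ell\Z\subseteq\mathcal{X}\subseteq K_e$. If $(\omega_i)$ is a $\Q$-basis of $K_e$, then $K_e$ is the set of sums $\sum_i\omega_ix_i/x_0$ with $x_i,x_0\in\mathcal{X}$ and $x_0\ne0$. So $R\cap K_e$ is diophantine. \qed

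\head{3.2 Reductions for Theorem 1.} The coefficients of a diophantine definition lie in some layer, and solutions can be searched for with the oracle. So (i) and (ii) are necessary.

Let $X$ satisfy (i) and (ii). Replacing $K$ by a layer, we may assume that $X$ is $G$-stable, and that $\sqrt{-1}$ lies either in $K$ or outside $L$. In the second case, $L$ is the union of the subfields of the $K_n(\sqrt{-1})$ fixed by all elements of order two in their Galois groups over $K$. So $L$ is computable from $L(\sqrt{-1})$, and by Lemma 1.1(iii) we may pass to that field. Hence we can take $K$ totally complex.

By \cite{KP} or \cite{ABHS}, $\Z$ is diophantine over the ring of integers of every number field. Theorem 2 then shows that $\Z$ is diophantine over $\OO_L$. Using an integral basis and DPRM, every listable set of tuples from $\OO_K$ is diophantine over $\OO_L$.

\head{3.3 Listable unions of conjugacy classes are diophantine.} Let $Z$ be a listable set of $r$-tuples of algebraic integers. Let $Z^*$ be the set of tuples of algebraic integers that are conjugate over $K$ to an element of $Z$. We claim that $Z^*\cap\OO_L^r$ is diophantine over $\OO_L$.

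Given non-zero integers $k_j$ and certificates $\mathbf{M}_j$ for $1\le j\le r$, let $Y$ be the set of tuples $y'$ of algebraic integers such that each $k_jy'_j$ is a difference of two elements of $C(\mathbf{M}_j)$. By Lemma 1.6, $Y$ is finite and can be computed. Let $E$ be the set of all tuples $((k_j,\mathbf{M}_j)_j,c,b,g)$, with $c\in\Z^r$, $b\in\Z$ and $g\in\OO_K$, such that
$$\text{every $y'\in Y$ for which $b-c\cdot y'$ divides $g$ belongs to $Z^*$.}$$
The set $E$ is listable, hence diophantine by 3.2. We show that $y\in\OO_L^r$ lies in $Z^*$ if and only if there are an element of $E$ and $x_j,x'_j\in L$ such that
$$\left\{\begin{array}{cl}
\text{(a)}&x_j\text{ and }x_j'\text{ obey }\mathbf{M}_j\quad(1\le j\le r),\\
\text{(b)}&k_jy_j=x_j-x_j'\quad(1\le j\le r),\\
\text{(c)}&b-c\cdot y\text{ divides }g.
\end{array}\right.$$
These conditions are diophantine, since the test sets are fixed.

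If the conditions hold, then (a), (b) and Lemma 1.6 give $y\in Y$, and (c) gives $y\in Z^*$.

Conversely let $y\in Z^*$. Lemma 1.7 provides data satisfying (a) and (b). Choose $c$ such that $y'\mapsto c\cdot y'$ is injective on the union of $Y$ and the set of conjugates of $y$. Let $f\in\OO_K[T]$ be the minimal polynomial of $c\cdot y$ over $K$, and put $g=f(b)$. Then (c) holds for every $b$.

If $y'\in Y$ is not conjugate to $y$, then $f(c\cdot y')\ne0$. If moreover $b-c\cdot y'$ divides $g$, then it divides $f(c\cdot y')$. Taking norms shows that this is impossible for large $b$. So for large $b$ our tuple lies in $E$, and the claim is proved.

\head{3.4 Removing the oracle.} Fix a machine that enumerates $X$ with oracle $L$. Let $Z$ be the set of $(r+1)$-tuples $(z,\theta)$ of algebraic integers such that, for some $n$:
\begin{itemize}
\item $K(\theta)$ is Galois of degree $p^n$ over $K$;
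\item the machine, run with oracle $K(\theta)$, prints $z$ before asking about any number of degree greater than $p^n$ over $K$.
\end{itemize}
This set is listable without an oracle.

Suppose that $(x,\theta')\in\OO_L^{r+1}$ is conjugate to $(z,\theta)\in Z$. Then $K(\theta)=K_n$, which contains every element of $L$ of degree at most $p^n$ over $K$. So the machine received the same answers as it would have from $L$. Hence $z\in X$, and $x\in X$ because $X$ is $G$-stable. Conversely, if $x\in X$ and $\theta$ is an integral generator of a high enough layer, then $(x,\theta)\in Z$.

Thus $X$ is the projection of $Z^*\cap\OO_L^{r+1}$, and it is diophantine by 3.3.

Finally, the set of solvable equations over $\OO_L$ is listable relative to $L$, so it reduces to the halting problem with oracle $L$. That halting problem is a subset of $\Z$ satisfying (i) and (ii). It is therefore diophantine, which gives the opposite reduction. \qed

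\sect{4. Proof of the proposition and open cases}

\noindent\textbf{4.1 Choice of the base field.} By Weil restriction we may replace $K$ by a finite extension $K'$, and $L$ by $LK'$. First adjoin $\mu_{4p}$. The field $L$ has finitely many quadratic subfields, and each contains finitely many $t$ for which $t$ and $1-t$ are units outside $p$. So we can choose $N$ in 2.2 with $t\notin L$. Now adjoin $t$. Every layer then has an automorphism that sends $t$ to $1/t$, and so interchanges the primes above $\p_1$ with those above $\p_2$.

For each large $n$ we will find $d$, a $p$-th power at the primes above $p$, such that $B_d(K)$ is infinite and $\dim\Sel_\pi(B_d/K_n)=O(1)$. Here and below, $O(1)$ is bounded independently of $n$ and $d$. Lemma 2.5 then proves the Proposition.

\head{4.2 Auxiliary primes.} For $F=K_n$ or $F=L$, let $H_i(F)\subseteq H^1(F,\F_p)$ consist of the classes that are unramified outside $\p_i$ and locally trivial above $\p_{3-i}$.

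The restriction map $H_i(K_n)\to H_i(L)^{\Gal(L/K_n)}$ has kernel of dimension at most $1$. Its cokernel has dimension at most $s$, with $s$ as in Lemma 2.5. Indeed, an invariant class lifts to $K_n$, and the lift is unramified outside $p$. At a prime $v\mid\p_{3-i}$ the lift lies in $H^1(L_w/K_{n,v},\F_p)$, which has dimension at most $1$ and vanishes if $v$ splits completely in $L$.

It follows that the dual $X_i$ of $H_i(L)$ is finitely generated over the discrete valuation ring $\F_p[[G]]$. If $\mu$ is its rank, then
\begin{equation}\label{size}
\dim H_i(K_n)=\mu p^n+O(1).
\end{equation}
By the symmetry in 4.1, $\mu$ does not depend on $i$.

Choose $g_1,\dots,g_\mu\in\Gal(\overline{\Q}/L)$ whose images generate submodules of finite index in both $X_1$ and $X_2$. This is possible because the Galois group maps onto the dual of $H_1(L)+H_2(L)$, and we only have to avoid the zeros of two non-zero determinants over the infinite ring $\F_p[[G]]$. Replace each $g_j$ by its commutator with a lift of a topological generator $\gamma$ of $G$. This multiplies its images by $\gamma-1$, so the indices remain finite, and $g_j$ now acts trivially on every abelian extension of $K$.

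Given $n$, consider the compositum of $K_n$, the Hilbert class field of $K$, and the fields cut out by $H_1(K_n)$ and $H_2(K_n)$. By Chebotarev's theorem there are distinct primes $\q_1,\dots,\q_\mu$ of $K$, not above $p$, whose Frobenius classes in this field are those of the $g_j$. They are principal and split completely in $K_n$. Let $\kappa$ generate their product.

Let $H_i^-\subseteq H_i(K_n)\subseteq H_i^+$ be the groups obtained by requiring local triviality, respectively by imposing no condition, at the primes dividing $\kappa$. A class in $H_i^-$ vanishes on all conjugates of the $g_j$, so $\dim H_i^-=O(1)$.

Since $\mu_p\subset K$, the local conditions defining $H_i^+$ and $H_{3-i}^-$ are dual to each other. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} expresses $\dim H_i^+-\dim H^-_{3-i}$ as the sum, over all places $v$ of $K_n$, of the dimension of the local condition minus $1$. The non-zero terms are $[K_{n,v}:\Q_p]+1$ for $v\mid\p_i$, $-1$ for $v\mid\p_{3-i}$ and for $v\mid\infty$, and $1$ for $v\mid\kappa$. By 4.1 the terms at $p$ and $\infty$ cancel, so the sum is $\mu p^n$. With (\ref{size}) we obtain
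\begin{equation}\label{small}
\dim H_i^-=O(1),\qquad\dim\bigl(H_i^+/H_i(K_n)\bigr)=O(1).
\end{equation}

\head{4.3 A twist with a point of infinite order.} Let $\chi$ be an id\`ele class character onto $\Z_p$ that defines $L$, and let $\chi_p$ be its restriction to $(K\otimes\Q_p)^*$. Fix $\beta\in\OO_K$ prime to $p$ with $\chi_p(\beta)\ne0$, and let $c_0$ be the valuation of $\chi_p(\beta)$. Fix a multiple $b>N$ of $p$ so large that $1-p^b$ and $1-tp^b$ are $p^{c_0+1}$-th powers in $K\otimes\Q_p$. These choices do not depend on $n$.

Take $n>c_0$ and $c$ much larger than $b$. Choose $u_0,v_0\in\OO_K$ with
$$(u_0,v_0)\equiv(\beta,\beta p^b)\bmod p^c,\qquad(u_0,v_0)\equiv(\kappa,1)\bmod\kappa^2 .$$
Put $u=u_0+p^c\kappa^2X$ and $v=v_0+p^c\kappa^2Y$. The polynomials
$$\psi_1=u/\kappa,\qquad\psi_2=v/p^b,\qquad\psi_3=u-v,\qquad\psi_4=u-tv$$
have integral coefficients, and their values are prime to $p\kappa$. At any other prime the residue field has at least four elements, because it contains $\sqrt{-1}$ and $t\not\equiv0,1$. So there we can choose $u/v\not\equiv0,1,t,\infty$. By Lemma 1.2, there are infinitely many ratios $x=u/v$ for which each $\psi_j$ generates a power of a prime $\mathfrak{r}_j$.

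For such an $x$ put
$$d=\frac{(1-x)(x-t)}{x}=\frac{(v-u)(u-tv)}{uv}.$$
Then $(x,1)\in C_d(K)$. The class $[(x,1)]-[0]$ corresponds to a point of $B_1$ of degree at most $p$ over $K$. There are only finitely many torsion points of such degree, and $C_1$ embeds in $B_1$. We may therefore choose $x$ so that $B_d(K)$ is infinite.

At the primes above $p$, the element $d$ is close to $-(1-p^b)(1-tp^b)/p^b$, so it is a $p$-th power. It has valuation $-1$ at each $\q_j$, and it is a unit outside $p$, $\kappa$ and the $\mathfrak{r}_j$.

By reciprocity $\chi_p(\kappa)\equiv0\bmod p^n$. Hence $\chi_p(\psi_j)\equiv\chi_p(\beta)\not\equiv0\bmod p^{c_0+1}$ for all $j$. By reciprocity again, at most $p^{c_0}$ primes of $K_n$ lie above each $\mathfrak{r}_j$.

\head{4.4 The Selmer group is bounded.} Write the classes of $\Sel_\pi(B_d/K_n)$ as $c_1e_1+c_2e_2$. Those that are unramified above the $\mathfrak{r}_j$ form a subspace of codimension at most $8p^{c_0}$. For these, $c_i\in H_i^+$ by Lemmas 2.3 and 2.4.

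By (\ref{small}), on a further subspace of codimension $O(1)$ we have $c_i\in H_i(K_n)$ for $i=1,2$. Such a class is unramified above $\kappa$, so it is locally trivial there by Lemma 2.4. Thus $c_i\in H_i^-$, and (\ref{small}) gives $\dim\Sel_\pi(B_d/K_n)=O(1)$. This proves the Proposition. \qed

\head{Remarks.} (i) We have not been able to treat $\Z_p^d$-extensions with $d\ge2$. Two steps fail. In Lemma 1.4, a character of a subgroup of bounded order no longer cuts out a discrete valuation ring. In 4.3, each $\mathfrak{r}_j$ would have infinitely many primes above it.

(ii) Theorem 2 does not reach the field $L$ itself, because the proof needs divisibility at the primes that split far up the tower. Is $K$ diophantine over $L$ for every $\Z_p$-extension $L/K$?

{\small
\begin{thebibliography}{99}
\bibitem{ABHS} L. Alp\"oge, M. Bhargava, W. Ho and A. Shnidman, Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field, arXiv:2501.18774.
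\bibitem{BL} S. Bosch and W. L\"utkebohmert, Stable reduction and uniformization of abelian varieties I, Math. Ann. 270 (1985); II, Invent. Math. 78 (1984).
\bibitem{CPZ} G. Cornelissen, T. Pheidas and K. Zahidi, Division-ample sets and the Diophantine problem for rings of integers, J. Th\'eor. Nombres Bordeaux 17 (2005).
\bibitem{Davis} M. Davis, Hilbert's tenth problem is unsolvable, Amer. Math. Monthly 80 (1973).
\bibitem{Demeyer} J. Demeyer, Recursively enumerable sets of polynomials over a finite field are Diophantine, Invent. Math. 170 (2007).
\bibitem{EG} J.-H. Evertse and K. Gy\H{o}ry, \emph{Unit Equations in Diophantine Number Theory}, Cambridge University Press, 2015.
\bibitem{FvdP} J. Fresnel and M. van der Put, \emph{Rigid Analytic Geometry and Its Applications}, Birkh\"auser, 2004.
\bibitem{NF} \emph{Hilbert's tenth problem over number fields}, preprint, arXiv:2612.08971.
\bibitem{Kai} W. Kai, Linear patterns of prime elements in number fields, arXiv:2306.16983.
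\bibitem{KP} P. Koymans and C. Pagano, Hilbert's tenth problem via additive combinatorics, arXiv:2412.01768.
\bibitem{Mazur} B. Mazur, Rational points of abelian varieties with values in towers of number fields, Invent. Math. 18 (1972).
\bibitem{MR} B. Mazur and K. Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, Invent. Math. 181 (2010).
\bibitem{MRS1} B. Mazur, K. Rubin and A. Shlapentokh, Existential definability and diophantine stability, J. Number Theory 254 (2024).
\bibitem{MRS2} B. Mazur, K. Rubin and A. Shlapentokh, The first-order theory of the ring of integers of any abelian extension of $\Q$ is undecidable, arXiv:2611.19103.
\bibitem{Milne} J. S. Milne, \emph{Arithmetic Duality Theorems}, 2nd ed., 2006.
\bibitem{MuR} K. M\"uller and A. Ray, Hilbert's tenth problem for families of $\Z_p$-extensions of imaginary quadratic fields, arXiv:2406.01443.
\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.
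\bibitem{Poonen} B. Poonen, Rank stability makes rings of integers diophantine, preprint.
\bibitem{RW} A. Ray and T. Weston, Hilbert's tenth problem in anticyclotomic towers of number fields, arXiv:2302.04157.
\bibitem{Tri} N. Triantafillou, Restriction of scalars Chabauty and the $S$-unit equation, arXiv:2006.10590.
\bibitem{Wash} L. Washington, The non-$p$-part of the class number in a cyclotomic $\Z_p$-extension, Invent. Math. 49 (1978).
\bibitem{Zywina} D. Zywina, Rank one elliptic curves and rank stability, arXiv:2505.16960.
\end{thebibliography}}

\end{document}
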